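\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ni}{\mathcal N}
\newcommand{\Ci}{\mathcal C}
\newcommand{\Di}{\mathcal D}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\tet}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\di}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cto}{\rightsquigarrow}
\newcommand{\noi}{\noindent}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

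\begin{document}
\title{The L\'evy net}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noi
The Brownian net consists of one-dimensional Brownian paths that coalesce on
contact and branch at an infinite rate. Its known constructions depend on the
ordering of paths, which is lost when paths can jump over each other. In this
paper, we construct and characterize a net for every L\'evy process on $\R$
of which two independent copies can meet, including the stable processes of
index $1<\alpha<2$. We show that it is the scaling limit of coalescing random
walks with weak branching as soon as one walk, and the meeting time of two
walks, converge. The proofs are based on relevant separation points, a notion
introduced for the Brownian net by Schertzer, Sun and Swart.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Introduction}

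The Brownian web is the scaling limit of coalescing random walks on the line.
It goes back to Arratia \cite{A79} and T\'oth and Werner \cite{TW98}, and was
given its present form in \cite{FINR04}. When the walks also branch, with a
probability per step of the order of the lattice spacing, the limit is the
{\em Brownian net} of Sun and Swart \cite{SS08} and Newman, Ravishankar and
Schertzer \cite{NRS10}. It describes, among other things, the potential
ancestors in a one-dimensional population under weak selection \cite{EFS17}.
In the limit, offspring are born at distance zero from their parent and
coalescence is instantaneous, so the branching rate has to be infinite. The
known constructions make sense of this with the help of planarity. They use
left-most and right-most paths, or the points where a forward path touches a
dual path.

It is natural to ask for webs and nets built from other L\'evy processes,
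which correspond to populations with long-range dispersal (see
\cite[Section~8]{SSS17} for open questions in this area). Without branching,
much is known. Coalescing Markov processes were related to stepping stone
models by Evans \cite{E97}. Evans, Morris and Sen \cite{EMS13} showed that
coalescing stable processes of index $\alpha>1$ come down from infinity.
Mountford, Ravishankar and Valle \cite{MRV19,MR21} constructed the {\em stable
web} and proved an invariance principle for it, and a web on the hierarchical
group is studied in \cite{GH26}. With branching, the closest result is due to
Sun, Swart and Yu \cite{SSY24}. They allow the walks to cross, but assume
moments of order $3+\eps$, and they identify the limit by comparison with the
Brownian net, which is already available. For stable processes with
$\alpha<2$, the paths in the limit are not ordered and there is no planar
dual. To our knowledge, no net has been constructed in this case.

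We solve this problem for all L\'evy processes that are able to coalesce. No
symmetry, scaling property or moment condition is needed. We construct the
{\em L\'evy net}, characterize its law, and prove an invariance principle whose
assumptions on the motion cannot be weakened.

The main idea comes from Schertzer, Sun and Swart \cite{SSS09}. They call a
separation point of the Brownian net {\em $(s,u)$-relevant} if it is reached by
a path from time $s$ and the paths that separate there stay apart until time
$u$. They show that the density of such points is the product of a factor from
the past and a factor from the future \cite[Proposition~2.9]{SSS09}. Hence only
locally finitely many branchings matter. This led to the finite graph
representation of \cite{SSS14}, and a discrete version is used for tightness
in \cite{SSY24}. We use the idea to {\em construct} the net. We test relevance
with the two non-branching paths that leave a branching point, so no ordering
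is needed. The factor from the future then involves only two walks. It can be
computed by Fourier analysis, and it is never more singular than in the
Brownian case. As a result, an expansion to second order in relevant
branchings is accurate up to $O(h^{3/2})$ over a time $h$. This error is
$o(h)$, so the expansion determines the whole process.

\subsection{Discrete nets}\label{S:disc}

Let $X$ be a L\'evy process on $\R$ with
$\E[e^{i\tet X_t}]=e^{-t\psi(\tet)}$. We always assume that
\begin{equation}\label{H}
\int_\R\frac{\di\tet}{1+2\re\psi(\tet)}<\infty.
\end{equation}
If this fails, then by Kesten's criterion \cite[Section~43]{Sa99}, two
independent copies of $X$ a.s.\ never meet, for almost every initial distance.

Let $\de_n\in(0,1]$ tend to zero, and put $\La_n:=\de_n\Z$ and
$\T_n:=[-\pi/\de_n,\pi/\de_n]$. Let $p_n$ and $\beta_n$ be finite measures on
$\La_n\setminus\{0\}$. For all $x,z\in\La_n$, draw {\em jump arrows} and {\em
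branching arrows} from $x$ to $x+z$ at the times of independent Poisson
processes on $\R$ with rates $p_n(z)$ and $\beta_n(z)$. A path of the {\em
discrete net} must follow every jump arrow out of its current position, may
follow any branching arrow, and otherwise stays where it is. Let $\Ni_n(x,s)$
be the set of such paths starting from $x$ at time $s$.

Let $D_s$ be the space of c\`adl\`ag paths $\pi:[s,\infty)\to\R$ with the
Skorohod topology. The paths in $\Ni_n(x,s)$ have finitely many restrictions
to each bounded interval, and $\Ni_n(x,s)$ is a compact subset of $D_s$. We
give the space of compact subsets of $D_s$ the Hausdorff topology, with
$\emptyset$ as an isolated point. This is a Polish space.

Put
\[
\psi_n(\tet):=\sum_zp_n(z)(1-e^{i\tet z}),\qquad
\phi_n(\tet):=\sum_z\beta_n(z)(1-e^{i\tet z}).
\]
For a {\em branching parameter} $b\in[0,\infty)$, our assumptions are:
\begin{itemize}
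\item[(A1)] $\psi_n\to\psi$ pointwise.
\item[(A2)] $\int_{\T_n}(1+2\re\psi_n)^{-1}\di\tet\to
\int_\R(1+2\re\psi)^{-1}\di\tet$.
\item[(A3)] Either $\beta_n=b\de_np_n$ for all $n$, or the $\beta_n$ are
symmetric, $\phi_n\to0$ pointwise, and
$\pi^{-1}\int_{\T_n}\phi_n\,(1+2\re\psi_n)^{-1}\di\tet\to b$.
\end{itemize}
Condition (A1) says that one walk converges to $X$. Given (A1), condition (A2)
is equivalent to the convergence of the meeting time of two walks; see
Lemma~\ref{L:web} and the remark after it. The first alternative in (A3) gives
the dual of the biased voter model. The second allows, for instance,
nearest-neighbour branching. Sequences satisfying (A1)--(A3) exist for every
$\psi$ and $b$ by Lemma~\ref{L:exist}.
\medskip

\noi{\bf Example} Let $q$ be a centered law on $\Z$ whose support generates
$\Z$, in the domain of attraction of a stable law of index $\alpha\in(1,2)$.
Take $\de_n=1/n$ and $p_n(z)=c_nq(nz)$, with $c_n$ such that (A1) holds. The
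function $\sum_xq(x)(1-\cos\tet x)$ is positive for $0<|\tet|\leq\pi$ and
regularly varying at zero with index $\alpha$. For $1<\alpha'<\alpha$,
Potter's bounds give $\re\psi_n(\tet)\geq c|\tet|^{\alpha'}$ when
$1\leq|\tet|\leq\pi n$. So (A2) holds by dominated convergence.

\subsection{Characterization of the L\'evy net}

We first describe the positions of the paths at a fixed time. To keep track of
ancestry, we use colours. A {\em configuration} is a tuple
$A=(A_1,\ldots,A_m)$ of finite subsets of $\R$, where $m\geq1$ and $A_i$ is the
set of points that carry colour $i$. We write $x\in A$ if
$x\in\bigcup_iA_i$, and $|A|$ for the number of such points. Convergence
$A^n\to A$ means that eventually $A^n$ has the same $m$ and the same number of
points as $A$, and that for each $j$, its $j$-th point from the left has the
colours of the $j$-th point of $A$ and converges to it. The space $E$ of all
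configurations is then a countable disjoint union of open subsets of Euclidean
spaces. Let $\Ci$ be the class of continuous $F:E\to\R$ that are bounded on
$\{|A|\leq k\}$ for each $k$.

Let the points of $A$ move as independent copies of $X$, where two points that
meet merge and pool their colours. We write $S_tF(A)$ for the expectation of
$F$ at time $t$. For $x\in A$, let $A^{x,z}$ be obtained by adding $x+z$ to
each $A_i$ that contains $x$. Put
\[
a(r):=\frac1{2\pi}\int_\R\frac{1-\cos\tet r}{1+2\re\psi(\tet)}\,\di\tet.
\]
The effect of one branching, observed a time $t>0$ later, is given by
\begin{equation}\label{Rdef}
R_tF(A):=\lim_{r\downarrow0}\frac b{4a(r)}\sum_{x\in A}
\big[S_tF(A^{x,r})+S_tF(A^{x,-r})-2S_tF(A)\big]\qquad(F\in\Ci).
\end{equation}
We show in Proposition~\ref{P:R} that this limit exists, belongs to $\Ci$, and
is $O(t^{-1/2})$ as $t\downarrow0$. Writing
$(U*V)_t:=\int_0^tU_sV_{t-s}\,\di s$, we can therefore define
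\begin{equation}\label{Qdef}
Q:=S+S*R+S*R*R.
\end{equation}

\begin{theorem}\label{T:semi}{\bf[Branching-coalescing L\'evy processes]}\\
Assume (\ref{H}) and let $b\geq0$. There is a unique semigroup
$(P_t)_{t\geq0}$ of probability kernels on $E$ such that, for some $C<\infty$,
\begin{equation}\label{char}
\int P_t(A,\di A')|A'|^3\leq C|A|^3\quad\mbox{and}\quad
|P_tF(A)-Q_tF(A)|\leq C|A|^3t^{3/2}\|F\|_\infty
\end{equation}
for all $t\in[0,1]$, $A\in E$ and bounded continuous $F$. Moreover,
$P_t(A,\cdot)$ is weakly continuous in $A$.
\end{theorem}

Now let $z_i=(x_i,s_i)$, $1\leq i\leq m$, be distinct points of $\R^2$. Let
$t_0<\cdots<t_k$ be times that include all $s_i$, with $t_0=\min_is_i$. We
build a finite random directed graph $\Gamma$ with vertex set
$\bigcup_jV_j\times\{t_j\}$. Start with $V_0:=\{x_i:s_i=t_0\}$. Given the graph
up to level $j$, with $V_j=\{y_1<\cdots<y_l\}$, sample
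\[
(B_1,\ldots,B_l)\quad\mbox{from}\quad
P_{t_{j+1}-t_j}\big((\{y_1\},\ldots,\{y_l\}),\,\cdot\,\big).
\]
For each $e\leq l$, draw edges from $(y_e,t_j)$ to all points of
$B_e\times\{t_{j+1}\}$. Then put
$V_{j+1}:=B_1\cup\cdots\cup B_l\cup\{x_i:s_i=t_{j+1}\}$.

\begin{theorem}\label{T:net}{\bf[Characterization of the L\'evy net]}\\
Assume (\ref{H}) and let $b\geq0$. There is a family of random compact sets
$\Ni(x,s)\subset D_s$, $(x,s)\in\R^2$, called the L\'evy net with exponent
$\psi$ and branching parameter $b$, with the following property. For all
points $z_i$ and times $t_j$ as above, the sets
\begin{equation}\label{proj}
\big\{(\pi(t_j))_{j:\,t_j\geq s_i}:\pi\in\Ni(z_i)\big\}\qquad(1\leq i\leq m)
\end{equation}
are jointly distributed as the sets of directed paths in $\Gamma$ from $z_i$
to level $k$. This property determines the joint law of any countable
subfamily.
\end{theorem}

\subsection{Convergence and basic properties}

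We also want to start paths from every site. When $X$ has jumps, the set of
all these paths is not tight, since some of them make a large jump right after
they start. As in \cite{MRV19}, we therefore look at paths only once they have
a positive age. For $S<s$ and $L>0$, put
\begin{equation}\label{old}
\Ni^{S,s,L}(A):=\big\{\pi|_{[s,\infty)}:\pi\in\Ni(x,S),\ x\in A,\
|\pi(s)|\leq L\big\},
\end{equation}
where $A\subset\R$ is countable. We also put
$\xi_{s,t}(A):=\{\pi(t):\pi\in\Ni(x,s),\ x\in A\}$ and
$\xi_{s,t}(x):=\xi_{s,t}(\{x\})$. The same objects for the discrete net are
denoted by $\Ni_n^{S,s,L}$ and $\xi^n_{s,t}$.

\begin{theorem}\label{T:conv}{\bf[Convergence to the L\'evy net]}\\
Assume (\ref{H}) and {\rm(A1)--(A3)}.
\begin{itemize}
\item[\rm(a)] If $(x_i,s_i)$, $1\leq i\leq m$, are distinct and
$\La_n\ni x^n_i\to x_i$, then $(\Ni_n(x^n_i,s_i))_{i\leq m}$ converges in law
to $(\Ni(x_i,s_i))_{i\leq m}$.
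\item[\rm(b)] Let $S<s$, $L>0$, and let $\Di\subset\R$ be deterministic,
countable and dense. Then a.s.\ $\xi_{S,s}(\Di)$ is locally finite and
$\Ni^{S,s,L}(\Di)$ is compact. Up to null sets, neither depends on $\Di$.
Moreover, $\Ni_n^{S,s,L}(\La_n)$ converges in law to $\Ni^{S,s,L}(\Di)$. This
holds jointly for finitely many triples $(S,s,L)$, and jointly with {\rm(a)}.
\end{itemize}
\end{theorem}

The next result shows that the branching survives in the limit, and explains
the meaning of $b$.

\begin{theorem}\label{T:prop}{\bf[Basic properties]}\\
Let $b>0$ and put $u_\la:=\frac1{2\pi}\int_\R(\la+2\re\psi)^{-1}\di\tet$.
\begin{itemize}
\item[\rm(a)] As $t\downarrow0$, one has
$\P[|\xi_{0,t}(0)|\geq2]=K(t)(1+O(\sqrt t))$ and $K(t)/t\to\infty$, where
$K(0)=0$ and $\int_0^\infty e^{-\la t}\di K(t)=b/(2\la u_\la)$. For
$\psi(\tet)=|\tet|^\alpha$,
\[
K(t)=\frac{2^{1/\alpha-1}\alpha\sin(\pi/\alpha)}{\Gamma(1+1/\alpha)}\,
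b\,t^{1/\alpha}.
\]
\item[\rm(b)] If paths are started from an independent Poisson point set
$\Theta$ of intensity $b$, then $\xi_{0,t}(\Theta)$ has the law of $\Theta$ for
each $t>0$.
\item[\rm(c)] If $X$ is strictly $\alpha$-stable, then for $c>0$ the map
$(x,t)\mapsto(cx,c^\alpha t)$ turns the net with parameter $b$ into the net
with parameter $b/c$.
\end{itemize}
\end{theorem}

For $O\subset\R$, put
\begin{equation}\label{zeta}
\zeta^n_t:=\{x\in\La_n:\xi^n_{-t,0}(x)\cap O\neq\emptyset\}\qquad(t\geq0).
\end{equation}
This is the set of sites of the favoured type in a {\em biased voter model}
started from $O\cap\La_n$. A site $x$ copies the type of $x+z$ at rate
$p_n(z)$, and at the extra rate $\beta_n(z)$ if that type is the favoured one.

\begin{corollary}\label{C:vot}{\bf[Long-range biased voter models]}\\
Assume (\ref{H}) and {\rm(A1)--(A3)}, and let $\partial O$ have Lebesgue
measure zero. Let $Y^n_t$ be the measure with mass $\de_n$ at each point of
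$\zeta^n_t$. Then the finite-dimensional distributions of $(Y^n_t)_{t>0}$
converge with respect to the vague topology. The limit is determined by
\[
\E\Big[\prod_{i=1}^m\int f_i\,\di Y_{t_i}\Big]=\int_{\R^m}
\P\big[\xi_{-t_i,0}(x_i)\cap O\neq\emptyset\ \forall i\big]
\prod_{i=1}^mf_i(x_i)\,\di x_i,
\]
for continuous functions $f_i$ with compact support.
\end{corollary}

\subsection{Outline and open problems}

Section~\ref{S:pair} deals with a single branching and constructs $R_t$. In
Section~\ref{S:rel}, we decompose the discrete net according to its relevant
separation points and prove Theorem~\ref{T:semi}. Theorems~\ref{T:net} and
\ref{T:conv}~(a) are proved in Section~\ref{S:path}, and the remaining results
in Section~\ref{S:inf}. The appendix supplies approximating walks for any
$\psi$.

Our results concern deterministic starting times. We do not know what takes
the place of the classification of special points in \cite{SSS09} when paths
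can cross. It would also be interesting to use the L\'evy net to construct
stochastic flows of kernels with jumps, along the lines of \cite{SSS14}.

\subsection{List of global notations}

\begin{tabular}{r@{\ \ }l}
$W^n_{s,t}(x)$: & position at time $t$ of the {\em web path} from $(x,s)$,\\
 & that is, the path that follows no branching arrow.\\
$E^n$: & configurations with all points in $\La_n$;\\
 & the maps $W^n_{s,t}$ and $\xi^n_{s,t}$ act on each colour separately.\\
$S^n_t,\ P^n_t$: & $S^n_tF(A):=\E[F(W^n_{0,t}(A))]$ and
$P^n_tF(A):=\E[F(\xi^n_{0,t}(A))]$.\\
$\P^z_n$: & law of two independent walks $X,X'$ with rates $p_n$, started from
$0$ and $z$.\\
$\tau$: & the first meeting time of $X$ and $X'$.\\
$\M_n,\ k_n$: & $\M_n:=\sum_z\beta_n(z)\P^z_n$ and $k_n(t):=\M_n[\tau>t]$.\\
$c,\ C,\ C_T$: & positive constants that do not depend on $n$ or on the
configuration.
\end{tabular}
\medskip

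\noi From now on, except in the appendix, (A1)--(A3) are in force.

\section{Pairs of walks}\label{S:pair}

\subsection{Meeting times}

We begin with some elementary facts. By Cauchy--Schwarz,
\begin{equation}\label{CS}
|\psi_n(\tet)+\psi_n(\ka)-\psi_n(\tet+\ka)|
=\Big|\sum_zp_n(z)(1-e^{i\tet z})(1-e^{i\ka z})\Big|
\leq2\sqrt{\re\psi_n(\tet)\re\psi_n(\ka)}.
\end{equation}
So $\sqrt{|\psi_n|}$ and $\sqrt{\re\psi_n}$ are subadditive, and the same holds
for $\phi_n$. Pointwise convergence of L\'evy exponents to a L\'evy exponent is
locally uniform \cite[Lemma~7.7]{Sa99}. Hence
\begin{equation}\label{om}
\omega(r):=\sup_n\sup_{|\tet|\leq r}\big(|\psi_n(\tet)|+|\phi_n(\tet)|\big)
\quad\mbox{satisfies}\quad\omega(0+)=0,\quad\omega(r)\leq C(1+r^2).
\end{equation}
By Scheff\'e's lemma, and by either alternative in (A3),
\begin{equation}\label{g}
g_n:=\frac{1_{\T_n}}{1+2\re\psi_n}\to g:=\frac1{1+2\re\psi}\mbox{ in }L^1(\R),
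\qquad\sup_n\int g_n\re\phi_n\,\di\tet<\infty.
\end{equation}
Since $|e^{-t\psi}|\leq C_tg$, the L\'evy process has a density at each time
$t>0$. Finally, the functions $f_\tet(y):=1-\cos\tet y$ satisfy
\begin{equation}\label{f}
f_\tet(x+y)\leq2f_\tet(x)+2f_\tet(y)\quad\mbox{and}\quad
1_{\{|y|\geq\eta\}}\leq\frac\eta2\int_{-2/\eta}^{2/\eta}f_\tet(y)\,\di\tet.
\end{equation}

For $\la>0$, $\ka\in\R$ and $z\in\La_n$, Fourier inversion gives
\begin{equation}\label{u}
u^n_{\la,\ka}(z):=\frac1{\de_n}\E^z_n\int_0^\infty
e^{-\la t+i\ka X_t}1_{\{X_t=X'_t\}}\di t
=\frac1{2\pi}\int_{\T_n}
\frac{e^{i\tet z}\,\di\tet}{\la+\psi_n(\tet)+\psi_n(\ka-\tet)}.
\end{equation}
The last integrand is bounded in modulus by $C_\la g_n$. By (\ref{g}),
$u^n_{\la,\ka}(0)$ converges to the same integral over $\R$ with $\psi$ in
place of $\psi_n$. We call this limit $u_{\la,\ka}$. It is continuous in
$(\la,\ka)$, and both $u^n_{\la,\ka}(0)$ and $u_{\la,\ka}$ have positive real
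part. The strong Markov property yields
\begin{equation}\label{hit}
\E^z_n\big[e^{-\la\tau+i\ka X_\tau};\tau<\infty\big]
=u^n_{\la,\ka}(z)/u^n_{\la,\ka}(0).
\end{equation}
In particular,
$\E^z_n[1-e^{-\tau}]=\int f_\tet(z)g_n(\tet)\di\tet/\int g_n\di\tet$. By
(\ref{g}), it follows that
\begin{equation}\label{near}
\lim_{\eta\downarrow0}\,\sup_n\sup_{|z|\leq\eta}\P^z_n[\tau>t]=0\qquad(t>0).
\end{equation}

For functions $F_n$ on $E^n$ and $F$ on $E$, we write $F_n\cto F$ if the $F_n$
are uniformly bounded on each set $\{|A|\leq k\}$, and $F_n(A_n)\to F(A)$
whenever $E^n\ni A_n\to A$. A diagonal argument shows that then $F\in\Ci$.
Conversely, each $F\in\Ci$ is the limit in this sense of its restrictions. We
will often use that if uniformly bounded functions converge along all
convergent sequences of arguments, then their integrals against weakly
convergent measures converge.

\begin{lemma}\label{L:web}{\bf[Convergence of coalescing walks]}\\
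Independent walks whose starting points converge to distinct limits converge
in law jointly with their pairwise meeting times. If $F_n\cto F$ and
$t_n\to t\geq0$, then $S^n_{t_n}F_n\cto S_tF$.
\end{lemma}
{\bf Proof} By (A1) and \cite[Corollary~VII.3.6]{JS03}, we may assume that the
vector of independent walks converges a.s., in the Skorohod topology, to a
vector $(X^i)$ of independent L\'evy processes. Fix a pair of indices. Let
$\Delta^n$ and $\Delta$ be the differences of the two coordinates, and let
$\tau_n$ and $\tau_\infty$ be their hitting times of zero.

Apply quasi-left-continuity to the entrance times of $\Delta$ into
$(-\eta,\eta)$, as $\eta\downarrow0$. It shows that a.s.\ $|\Delta|$ is bounded
away from zero on $[0,r]$ for each $r<\tau_\infty$. Hence
$\liminf\tau_n\geq\tau_\infty$. On the other hand, the entrance time of
$\Delta^n$ into $(-\eta,\eta)$ has upper limit at most $\tau_\infty$. The
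strong Markov property at this time and (\ref{near}) give
$\tau_n\to\tau_\infty$ in probability, in $[0,\infty]$.

Build the coalescing system from the independent paths by letting each cluster
follow its member of lowest index. The clusters at time $t$ are determined by
the relative order of $t$ and the pairwise meeting times $\tau_{ij}$. In the
limit, a.s.\ $\tau_{ij}\neq t$. Also, different pairs $\{i,j\}$ and $\{k,l\}$
a.s.\ do not meet at the same finite time. Indeed, if $l\notin\{i,j\}$, then
$X^l$ is independent of $(\tau_{ij},X^k_{\tau_{ij}})$ and has no atoms at
positive times. So with probability tending to one, the discrete clusters at
time $t_n$ agree with the limiting clusters at time $t$. Their positions
converge to distinct limits, which proves convergence in $E$.\qed

\noi{\bf Remark} Given (A1), condition (A2) is also necessary for the
convergence of meeting times. By (\ref{hit}), the measure with mass
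$\de_n\E^z_n[e^{-\tau}]$ at $z$ is $1/u^n_{1,0}(0)$ times the law under $\P^0_n$
of $X'-X$ at an independent standard exponential time. This law converges by
(A1). So if the meeting times converge to those of the L\'evy process, then
$u^n_{1,0}(0)$ has the same limit as for the walks of Lemma~\ref{L:exist}. This
is (A2).

\subsection{Separation of two walks}

The measure $\M_n$ describes a parent and its child after a branching. Its
total mass may diverge, but the part where the two stay apart for a positive
time converges.

\begin{lemma}\label{L:sep}{\bf[Separating pairs]}
\begin{itemize}
\item[\rm(a)] $k_n(t)\leq C(1\vee t^{-1/2})$ for all $t>0$.
\item[\rm(b)] For each stopping time $\sigma\leq\tau\wedge t$,
\[
\M_n\big[f_\tet(X_\sigma)+f_\tet(X'_\sigma)\big]
\leq|\phi_n(\tet)|+2|\psi_n(\tet)|\int_0^tk_n(r)\,\di r.
\]
\item[\rm(c)] The measures
$\mu_n:=e^{-t}\di t\,\M_n[(X_t,X'_t)\in\cdot\,,\ \tau>t]$ on
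$[0,\infty)\times\R^2$ converge weakly to a finite measure $\mu$ that depends
only on $\psi$ and $b$.
\end{itemize}
\end{lemma}
{\bf Proof} (a): By (\ref{u}) and (\ref{hit}),
\[
\int_0^\infty\la e^{-\la t}k_n(t)\,\di t=\M_n[1-e^{-\la\tau}]
=\frac{\int_{\T_n}\re\phi_n\,(\la+2\re\psi_n)^{-1}\di\tet}
{\int_{\T_n}(\la+2\re\psi_n)^{-1}\di\tet}.
\]
Let $1\leq\la\leq\de_n^{-2}$. The numerator is bounded by (\ref{g}). By
(\ref{om}), the range $|\tet|\leq\sqrt\la$ contributes at least $c\la^{-1/2}$
to the denominator. Since $k_n$ is nonincreasing, the choice $\la=1/t$ proves
the claim for $\de_n^2\leq t\leq1$, and hence for $t\geq1$. For $t<\de_n^2$, use
that $g_n\geq c\de_n^2$ on $\T_n$, so that
$k_n(t)\leq\beta_n(\La_n)=\frac{\de_n}{2\pi}\int_{\T_n}\re\phi_n\,\di\tet\leq
C/\de_n$.

(b): The generator of one walk maps $f_\tet$ to a function bounded by
$|\psi_n(\tet)|$. Apply optional stopping under $\P^z_n$, sum against
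$\beta_n(z)$, and use $\M_n[\tau\wedge t]=\int_0^tk_n$.

(c): Let $\la>0$ and $\ka=\ka_1+\ka_2$. We write
$\int_0^\tau=\int_0^\infty-\int_\tau^\infty$ and use (\ref{hit}) to get
\begin{equation}\label{LF}
\M_n\Big[\int_0^\tau e^{-\la t+i\ka_1X_t+i\ka_2X'_t}\di t\Big]
=\frac{I_n/u^n_{\la,\ka}(0)-\phi_n(\ka_2)}{\la+\psi_n(\ka_1)+\psi_n(\ka_2)},
\end{equation}
where
\[
I_n:=\sum_z\beta_n(z)\big(u^n_{\la,\ka}(0)-u^n_{\la,\ka}(z)\big)
=\frac1{2\pi}\int_{\T_n}
\frac{\phi_n(\tet)\,\di\tet}{\la+\psi_n(\tet)+\psi_n(\ka-\tet)}.
\]
We claim that $I_n\to b/2$. If $\phi_n=b\de_n\psi_n$, then periodicity allows
the substitution $\tet\mapsto\ka-\tet$. Adding the two expressions for $I_n$
gives $2I_n=b(1-\de_n\la u^n_{\la,\ka}(0))\to b$.

In the second case of (A3), the nonnegative measure $\phi_ng_n\di\tet$ has
total mass tending to $\pi b$, and its mass on each bounded set tends to zero.
It therefore suffices to show that the bounded ratio
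\[
\frac{1+2\re\psi_n(\tet)}{\la+\psi_n(\tet)+\psi_n(\ka-\tet)}
\]
tends to one as $|\tet|\to\infty$ with $\tet\in\T_n$, uniformly in $n$. By
(\ref{CS}), its numerator and denominator differ by at most
$C_{\la,\ka}(1+\sqrt{\re\psi_n(\tet)})$. By subadditivity of $\sqrt{\re\psi_n}$,
we have $g_n(\tet)\leq C\int_{|\tet|-1}^{|\tet|}g_n$, which tends to zero
uniformly in $n$ by (\ref{g}). So $\re\psi_n(\tet)\to\infty$ uniformly, and the
claim follows.

Thus (\ref{LF}) converges to
\begin{equation}\label{LFlim}
\frac b{2u_{\la,\ka}\,(\la+\psi(\ka_1)+\psi(\ka_2))}.
\end{equation}
The case $\la=1/2$, $\ka_1=\ka_2=0$ gives tightness of the time marginals of
$\mu_n$. The case $\la=1$ and L\'evy's continuity theorem give tightness of the
space marginals. The values for $\la\geq1$ identify the limit.\qed

\subsection{The branching operator}

We now add the other particles. For $A\in E^n$, put
\[
R^n_tF(A):=\sum_{x\in A}\sum_z\beta_n(z)\big[S^n_tF(A^{x,z})-S^n_tF(A)\big].
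\]
If the web paths from $x$ and $x+z$ have met by time $t$, then
$W^n_{0,t}(A^{x,z})=W^n_{0,t}(A)$. Hence
\begin{equation}\label{Rbd}
|R^n_tF(A)|\leq2|A|\,k_n(t)\sup_{|A'|\leq|A|+1}|F(A')|.
\end{equation}

\begin{proposition}\label{P:R}{\bf[Convergence of one branching]}\\
For $t>0$ and $F\in\Ci$, the limit in (\ref{Rdef}) exists. If $F_n\cto F$, then
$R^n_tF_n\cto R_tF$.
\end{proposition}
{\bf Proof} Let $A_n\to A$, and let $x_n\in A_n$ converge to $x\in A$. Let
$d_n$ be the term of $R^n_tF_n(A_n)$ that belongs to $x_n$. We first show that
$d_n$ has a limit that depends only on $F,A,x,t,\psi$ and $b$. In this proof,
constants may depend on $A$, $t$ and the bounds on $F_n$.

Construct the web paths from independent walks, giving first priority at
coalescence to $x_n$ and second priority to $x_n+z$. These two paths are then
$x_n+X$ and $x_n+X'$ up to time $\tau$. Let $Y$ be the vector of displacements
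of the independent walks attached to the other points of $A_n$, and extend
$\M_n$ to include $Y$. Choose $\eta>0$ such that the points of $A$ are more
than $4\eta$ apart. For $0<r\leq t/2$, let $G_r$ be the event that $X$, $X'$
and all coordinates of $Y$ stay in $(-\eta,\eta)$ during $[0,r]$. Put
$e_n(r):=\M_n[G_r^{\rm c},\ \tau>t]$, which is nondecreasing in $r$. We claim
that
\begin{equation}\label{err}
\lim_{r\downarrow0}\limsup_{n\to\infty}e_n(r)=0.
\end{equation}
Indeed, by (\ref{f}) and Lemma~\ref{L:sep}~(b), the $\M_n$-measure of the event
that $X$ or $X'$ is outside $(-\eta,\eta)$ at some time in $[0,\tau\wedge r]$
is at most
\[
2\sup_{|\tet|\leq2/\eta}|\phi_n(\tet)|+4\omega(2/\eta)\int_0^rk_n.
\]
The first term tends to zero with $n$, and the second is $O(\sqrt r)$. By
independence, the contribution of $Y$ is $k_n(t)$ times the probability that a
coordinate of $Y$ exits by time $r$. This is $O(r)$, by (\ref{f}) and optional
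stopping. This proves (\ref{err}).

Let $A_n(y,y',v)$ be obtained from $A_n$ by replacing $x_n$ by the points
$x_n+y$ and $x_n+y'$, both with the colours of $x_n$, and displacing the other
points by the vector $v$. Let $\chi(y,y',v)\in[0,1]$ be continuous, equal to
one if all coordinates lie in $[-\eta,\eta]$, and with compact support in the
set where all lie in $(-2\eta,2\eta)$. Put
\[
H_n(r,y,y',v):=\chi(y,y',v)
\big[S^n_{t-r}F_n(A_n(y,y',v))-S^n_{t-r}F_n(A_n(y,y,v))\big].
\]
As in (\ref{Rbd}),
\begin{equation}\label{Hbd}
|H_n(r,y,y',v)|\leq C\,\P^{y'-y}_n[\tau>t-r].
\end{equation}
For large $n$, no coalescence takes place up to time $r$ on the event
$G_r\cap\{\tau>r\}$. By the Markov property at time $r$, the contribution of
$G_r$ to $d_n$ is therefore $\M_n[H_n(r,X_r,X'_r,Y_r);G_r,\tau>r]$. The
contribution of $G_r^{\rm c}$ is at most $Ce_n(r)$ in modulus. By (\ref{Hbd})
and the Markov property, so is
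$\M_n[H_n(r,X_r,X'_r,Y_r);G^{\rm c}_r,\tau>r]$. With
$J_n(r,y,y'):=\E[H_n(r,y,y',Y_r)]$, we conclude that
\begin{equation}\label{dJ}
\big|d_n-\M_n[J_n(r,X_r,X'_r);\tau>r]\big|\leq Ce_n(r).
\end{equation}

The functions $H_n$ are uniformly bounded and converge along every convergent
sequence of arguments. If $y\neq y'$ in the limit, this follows from
Lemma~\ref{L:web}. If $y=y'$, then the limit is zero by (\ref{Hbd}) and
(\ref{near}). Hence the $J_n$ converge in the same sense, to a function $J$
that does not depend on the approximating sequences. Let $w$ be a continuous
probability density with compact support in $(0,r_0)$, where $r_0\leq t/2$.
Integrating (\ref{dJ}) against $w$ and using Lemma~\ref{L:sep}~(c), we get
\[
\limsup_{n\to\infty}\Big|d_n-\int w(r)e^rJ(r,y,y')\,\mu(\di r,\di y,\di y')
\Big|\leq C\limsup_{n\to\infty}e_n(r_0).
\]
By (\ref{err}), $d_n$ converges to a limit of the required kind. Thus
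$R^n_tF_n\cto\tilde R_tF$, where $\tilde R_t$ depends only on $\psi$ and $b$.

It remains to show that the expression in (\ref{Rdef}) tends to
$\tilde R_tF(A)$ along any sequence $r_j\downarrow0$. Put
$a_n(r):=\frac1{2\pi}\int f_\tet(r)g_n(\tet)\di\tet$. For large $j$, by
Lemma~\ref{L:web} and (\ref{g}), we can choose increasing indices $n_j$,
configurations $E^{n_j}\ni A'_j\to A$ and numbers
$r'_j\in\La_{n_j}\cap(0,2r_j]$ with the following two properties. First,
$a_{n_j}(r'_j)\geq a(r_j)/2$. Second, if the branching kernel is replaced by
the one with mass $b/(4a_{n_j}(r'_j))$ at each of $\pm r'_j$, then
$R^{n_j}_tF(A'_j)$ is within $1/j$ of the expression in (\ref{Rdef}) at
$r=r_j$. Integrating over $1/r\leq\tet\leq2/r$ shows that $a(r)\geq cr$ for
$r\leq1$. So the new kernels have $\phi_{n_j}(\tet)\leq C\tet^2r_j\to0$, and they
satisfy the second alternative of (A3). By the first part of the proof,
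$R^{n_j}_tF(A'_j)\to\tilde R_tF(A)$.\qed

\section{Relevant separation points}\label{S:rel}

\subsection{Decomposition of the discrete net}

In this section we pass from one branching to all of them. The following
definition is modelled on \cite[Section~2.3]{SSS09}.

\begin{defi}{\bf[Relevant separation points]}\\
Let $s<u$ and $A\subset\La_n$. A branching arrow from $x$ to $x'$ at time
$t\in(s,u]$ is {\em $(A,s,u)$-relevant} if some path from $A\times\{s\}$ is at
$x$ just before time $t$, and $W^n_{t,u}(x)\neq W^n_{t,u}(x')$. We then call
$(x,t)$ a relevant separation point and $W^n_{t,u}(x')$ its {\em endpoint}.
\end{defi}

\begin{proposition}\label{P:rel}{\bf[Decomposition at relevant separation
points]}
\begin{itemize}
\item[\rm(a)] The set $\xi^n_{s,u}(A)$ is the union of $W^n_{s,u}(A)$ and the
endpoints of the $(A,s,u)$-relevant separation points. The intensity of these
separation points at site $x$ and time $t$ is
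\begin{equation}\label{prod}
\P[x\in\xi^n_{s,t}(A)]\,k_n(u-t)\,\di t.
\end{equation}
\item[\rm(b)] On functions on $E^n$ that are bounded by a polynomial in $|A|$,
\begin{equation}\label{Duh}
P^n=S^n+P^n*R^n.
\end{equation}
\end{itemize}
\end{proposition}
{\bf Proof} Let $A\in E^n$. Switch off the branching after time $t$, and
consider
\[
Z_t:=W^n_{t,u}\big(\xi^n_{s,t}(A)\big)\qquad(s\leq t\leq u).
\]
Then $Z_s=W^n_{s,u}(A)$ and $Z_u=\xi^n_{s,u}(A)$. Jump arrows do not change
$Z$. At a branching arrow from $x$ to $x+z$ with $x\in B:=\xi^n_{s,t-}(A)$, the
process $Z$ moves from $W^n_{t,u}(B)$ to $W^n_{t,u}(B^{x,z})$. This changes
nothing if the arrow is not relevant, and otherwise adds its endpoint, with
the colours of $x$. This proves the first statement of (a) for finite sets, and
hence for all sets by taking unions.

The arrows before and after time $t$ are independent. So the Mecke formula for
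the Poisson process of branching arrows gives (\ref{prod}). Applied to the sum
of the jumps of $F(Z_t)$, it gives (\ref{Duh}). All sums converge absolutely,
since for fixed $n$ the number of particles is dominated by a Yule
process.\qed

\subsection{Moment bounds}

By Lemma~\ref{L:sep}~(a), we can fix $\gamma$ such that
$7\int_0^\infty e^{-\gamma t}k_n(t)\di t\leq1/2$ for all $n$. For a bounded
function $m\geq0$ on $[0,t]$ and a constant $m_0$, considering
$\sup_ue^{-\gamma u}m(u)$ shows that
\begin{equation}\label{Gron}
m(u)\leq m_0+7\int_0^um(r)k_n(u-r)\,\di r\quad\forall u\leq t
\qquad\mbox{implies}\qquad m(t)\leq2m_0e^{\gamma t}.
\end{equation}

\begin{lemma}\label{L:mom}{\bf[Number and displacement of descendants]}\\
For $t\leq T$, $\eta>0$ and finite $A\subset\La_n$:
\begin{itemize}
\item[\rm(a)] $\E[|\xi^n_{0,t}(A)|^j]\leq C_T|A|^j$ for $j=1,2,3$, and
$\E[|\xi^n_{0,t}(A)\setminus W^n_{0,t}(A)|]\leq C_T|A|\sqrt t$.
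\item[\rm(b)] $\E\big[|\{y\in\xi^n_{0,t}(0):|y|\geq\eta\}|\big]\leq
C_T\,t\,\omega(2/\eta)$.
\item[\rm(c)] $\P\big[|\pi(r)|\geq\eta\mbox{ for some }\pi\in\Ni_n(0,0),\
r\leq t\big]\leq C_T\,t\,\omega(4/\eta)$.
\end{itemize}
\end{lemma}
{\bf Proof} (a): For $F(A)=|A|^3$, we have
$R^n_tF(A)\leq|A|k_n(t)((|A|+1)^3-|A|^3)\leq7k_n(t)F(A)$. So the case $j=3$
follows from (\ref{Duh}) and (\ref{Gron}), and the other two from Jensen's
inequality. The last bound follows by integrating (\ref{prod}).

(b): Put $m(u):=\E[\sum_{y\in\xi^n_{0,u}(0)}f_\tet(y)]$. We sum $f_\tet$ over
the web path and over the endpoints of relevant separation points. By the Mecke
formula, (\ref{f}), Lemma~\ref{L:sep}~(b) and part~(a), for $u\leq t$,
\begin{align*}
m(u)&\leq u|\psi_n(\tet)|+\int_0^u\E\Big[\sum_{x\in\xi^n_{0,r}(0)}
\M_n\big[f_\tet(x+X'_{u-r});\tau>u-r\big]\Big]\di r\\
&\leq C_T\,t\,\omega(|\tet|)+2\int_0^um(r)k_n(u-r)\,\di r.
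\end{align*}
By (\ref{Gron}), $m(t)\leq C_Tt\,\omega(|\tet|)$. Now integrate over $\tet$ as
in (\ref{f}).

(c): We may assume that $t\,\omega(4/\eta)\leq1/4$. By (\ref{f}), the increment
of one walk over a given time at most $t$ is then smaller than $\eta/2$ in
modulus with probability at least $1/2$. At the first time when
$\xi^n_{0,\cdot}(0)$ has a point outside $(-\eta,\eta)$, follow the web path
from this point. By the strong Markov property, the probability in (c) is at
most twice the expectation in (b), with $\eta/2$ in place of $\eta$.\qed

\subsection{The limiting semigroup}

We prove Theorem~\ref{T:semi} together with the following statement.

\begin{proposition}\label{P:semi}{\bf[Convergence of transition laws]}\\
If $E^n\ni A_n\to A$, then $P^n_t(A_n,\cdot)\to P_t(A,\cdot)$ weakly. If $t>0$
and $N\subset\R$ is a Borel set of Lebesgue measure zero, then
$P_t(A,\cdot)$-almost every configuration has no point in $N$.
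\end{proposition}
{\bf Proof of Theorem~\ref{T:semi} and Proposition~\ref{P:semi}} Define $Q^n$
as in (\ref{Qdef}), using $S^n$ and $R^n$. Applying (\ref{Duh}) three times
gives $P^n-Q^n=P^n*R^n*R^n*R^n$. By (\ref{Rbd}) and Lemmas~\ref{L:mom}~(a) and
\ref{L:sep}~(a), for $h\leq1$ and $|F|\leq1$,
\begin{equation}\label{step}
|P^n_hF(A)-Q^n_hF(A)|\leq C|A|^3\Big(\int_0^hk_n\Big)^3\leq C|A|^3h^{3/2}.
\end{equation}
By Lemma~\ref{L:web}, Proposition~\ref{P:R} and dominated convergence,
$F_n\cto F$ implies $Q^n_hF_n\cto Q_hF$.

The operators $Q^n_h$ need not be contractions, so we truncate before we
iterate. Write $[y]:=(-1)\vee(y\wedge1)$. Let $F_n\cto F$ with $|F_n|\leq1$. Fix
$t>0$ and an integer $l\geq t$, and set $h:=t/l$. Define
\[
G^n_0:=F_n,\quad G^n_{j+1}:=[Q^n_hG^n_j],\qquad
G_0:=F,\quad G_{j+1}:=[Q_hG_j].
\]
By induction, $G^n_j\cto G_j$. Since $|P^n_hG^n_j|\leq1$, truncation can only
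decrease the error in (\ref{step}). Hence, by Lemma~\ref{L:mom}~(a),
\begin{equation}\label{tele}
|P^n_tF_n-G^n_l|(A)\leq\sum_{j=0}^{l-1}P^n_{t-(j+1)h}
\big|P^n_hG^n_j-G^n_{j+1}\big|(A)\leq C_t|A|^3l^{-1/2}.
\end{equation}
Letting first $n$ and then $l$ tend to infinity, we see that
$P^n_tF_n\cto P_tF$, where $P_tF:=\lim_{l\to\infty}G_l$. This limit depends only
on $F,t,\psi$ and $b$.

On a Polish space, a sequence of probability measures whose integrals converge
for every bounded continuous function converges weakly
\cite[Theorem~8.7.1]{Bo07}. So $P^n_t(A_n,\cdot)$ converges to a probability
measure $P_t(A,\cdot)$, which is weakly continuous in $A$ because
$P_tF\in\Ci$. The semigroup property follows from
$P^n_{s+t}F=P^n_s(P^n_tF)\cto P_sP_tF$. The bounds (\ref{char}) follow from
Lemma~\ref{L:mom}~(a) and (\ref{step}). If $P'$ is any semigroup that satisfies
(\ref{char}), then the estimate (\ref{tele}) applies to $P'$ and the bounded
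continuous functions $G_j$. So $P'_tF=\lim_lG_l=P_tF$.

Finally, (\ref{Duh}) and (\ref{Rbd}) give
$|P_hF(A)-S_hF(A)|\leq C|A|\sqrt h\,\|F\|_\infty$ for $h\leq1$ and bounded
continuous $F$, hence for all bounded measurable $F$. Let $F$ be the indicator
of having a point in $N$. Then $S_hF=0$, since $X_h$ has a density. Therefore
$P_tF(A)=P_{t-h}P_hF(A)\leq C_t|A|\sqrt h$, and we let $h\downarrow0$.\qed

\section{Sets of paths}\label{S:path}

\subsection{Tightness}

Lemma~\ref{L:mom} bounds expected numbers of descendants. This lets us apply
Chentsov's chaining argument, as in \cite[Section~10]{Bi99}, to all paths at
once.

\begin{lemma}\label{L:tight}{\bf[Tightness]}\\
If $\La_n\ni x_n\to x$, then the laws of $\Ni_n(x_n,s)$ are tight. For each weak
limit point and each fixed $t>s$, a.s.\ all its paths are continuous at $t$.
\end{lemma}
{\bf Proof} By translation, assume that $x_n=0$ and $s=0$. Below, $\pi$ ranges
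over $\Ni_n(0,0)$. We need a compact subset of $D_0$ that contains all $\pi$
with high probability, uniformly in $n$. By \cite[Theorems~12.4 and
16.5]{Bi99}, it suffices to control, for each integer $T$ and uniformly in
$\pi$, the supremum of $|\pi|$ on $[0,T]$, the oscillation near $0$ and $T$, and
\[
w''(\pi,h):=\sup\big\{|\pi(t_2)-\pi(t_1)|\wedge|\pi(t_3)-\pi(t_2)|:
0\leq t_1\leq t_2\leq t_3\leq T,\ t_3-t_1\leq h\big\}.
\]
By Lemma~\ref{L:mom}~(a) and (c) and the Markov property, for $t+h\leq T$,
\begin{equation}\label{osc}
\P\big[|\pi(r)-\pi(t)|\geq\eta\mbox{ for some }\pi\mbox{ and }r\in[t,t+h]\big]
\leq C_T\,h\,\omega(4/\eta).
\end{equation}
This controls the oscillations near $0$ and $T$. Since $\omega(0+)=0$, it also
controls the supremum.

Let $a_j(\pi)$ be the largest value of the minimum in $w''$ over three
consecutive points of the grid $T2^{-j}\Z\cap[0,T]$. For three given
consecutive times, Lemma~\ref{L:mom}~(a) and (b) bound the expected number of
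triples $(\pi(t_1),\pi(t_2),\pi(t_3))$ with both increments at least $\eta$ by
$C_T(2^{-j}\omega(2/\eta))^2$. Taking $\eta=2^{-j/8}$ and using (\ref{om}), we get
\begin{equation}\label{aj}
\P\big[\sup_\pi a_j(\pi)\geq2^{-j/8}\big]\leq C_T\,2^j\,2^{-2j}\,2^{j/2}
=C_T\,2^{-j/2}.
\end{equation}
Map each point of the $j$-th grid that is not in the previous grid to the
neighbour at which the value of $\pi$ is closer, and leave the other points
fixed. This map is nondecreasing and changes the value of $\pi$ by at most
$a_j(\pi)$. Iterating down to level $J$ and using right-continuity gives
$w''(\pi,T2^{-J-1})\leq2\sum_{j\geq J}a_j(\pi)$. By (\ref{aj}), this is at most
$C2^{-J/8}$ for all $\pi$, outside an event of probability $C_T2^{-J/2}$. This
proves tightness.

The compact sets that contain a path with oscillation greater than $2\eta$ on
$(t-h,t+h)$ form an open set. By (\ref{osc}), its probability under any limit
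law is $O(h)$. Letting $h\downarrow0$ and then $\eta\downarrow0$ proves the last
claim.\qed

\subsection{Construction of the net}

{\bf Proof of Theorems~\ref{T:net} and \ref{T:conv}~(a)} Fix points $z_i$ and
times $t_j$, and let $\Gamma_n$ be defined like $\Gamma$, with $P^n$ and
$x^n_i$ in place of $P$ and $x_i$. Arrows in disjoint time intervals are
independent, and paths of the discrete net can be concatenated. Hence the sets
(\ref{proj}) for $\Ni_n$ are distributed as the sets of directed paths in
$\Gamma_n$.

By Proposition~\ref{P:semi} and induction on the level, $\Gamma_n$ converges in
law to $\Gamma$. Here convergence of graphs means that they eventually agree as
graphs with ordered levels, and that the positions of the vertices converge.
Adding a new starting point causes no discontinuity, since by
Proposition~\ref{P:semi} it is a.s.\ not already a vertex of $\Gamma$.

By Lemma~\ref{L:tight}, the tuples $(\Ni_n(x^n_i,s_i))_{i\leq m}$ are tight, and
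in any limit point all paths are a.s.\ continuous at the times $t_j$.
Evaluation at these times is continuous at such paths. So the sets (\ref{proj})
converge in the Hausdorff metric along with the sets of paths. It follows that
every limit point has the property stated in Theorem~\ref{T:net}.

We next show that this property determines the law. For $\pi\in D_s$, let
$\Pi_j\pi$ be the step function that agrees with $\pi$ on
$\{s\}\cup(2^{-j}\Z\cap(s,j])$ and jumps only at these times. Then
$\Pi_j\pi\to\pi$ uniformly on compact subsets of $D_s$; see
\cite[Section~12, Lemma~3]{Bi99}. Hence $\Pi_j\Ni(z_i)\to\Ni(z_i)$ a.s.\ for any
random compact sets $\Ni(z_i)$. The property prescribes the joint law of the
finite sets $\Pi_j\Ni(z_i)$, and therefore that of their limits.

So the limit point is unique, which gives convergence. The limit laws for
different finite sets of points are consistent, and Kolmogorov's extension
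theorem yields the family $(\Ni(z))_{z\in\R^2}$.\qed

\section{Infinitely many starting points}\label{S:inf}

\subsection{A density bound}

Let $\rho_n(t):=\de_n^{-1}\P[0\in\xi^n_{0,t}(\La_n)]$ be the density per unit
length of the net started from all sites. Let $\rho^0_n(t)$ be the density of
$W^n_{0,t}(\La_n)$. Both functions are nonincreasing. We only need a crude
bound. For the web we use a pairing argument, of the kind found in
\cite{BG80,EMS13}.

\begin{lemma}\label{L:dens}{\bf[Density bound]}\\
One has $\rho_n(t)\leq Ct^{-2}$ for $0<t\leq1$.
\end{lemma}
{\bf Proof} Let $r=2^i\de_n\leq1$ with $i\geq0$ an integer, and put
\[
v(z):=\frac1{\de_n}\int_0^{r^2}\P^z_n[X_t=X'_t]\,\di t
=\frac1{2\pi}\int_{\T_n}e^{i\tet z}\int_0^{r^2}e^{-2t\re\psi_n(\tet)}\di t\,
\di\tet.
\]
The strong Markov property gives $\P^z_n[\tau\leq r^2]\geq v(z)/v(0)$. Also
$v(0)\leq e\,u^n_{1,0}(0)\leq C$. Let $B$ consist of $m$ sites in an interval of
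length $r$. For $|\tet|\leq1/r$, we have $|\sum_{x\in B}e^{i\tet x}|\geq m/2$,
and the inner integral above is at least $cr^2$ by (\ref{om}). Therefore
$\sum_{x,y\in B}v(x-y)\geq crm^2$, and
\[
\sum_{x,y\in B,\ x\neq y}\P^{x-y}_n[\tau\leq r^2]\geq crm^2-m.
\]
A uniformly chosen maximal pairing of $B$ contains any given pair with
probability at least $1/m$. Each of its pairs that meets reduces the number of
particles by one. So $\E[|W^n_{0,r^2}(B)|]\leq(1-c_0r)m+1$ for a constant
$c_0\in(0,1)$. Splitting $W^n_{0,t}(\La_n)$ into blocks of length $r$ and using
translation invariance, we obtain
\[
\rho^0_n(t+r^2)\leq(1-c_0r)\rho^0_n(t)+1/r.
\]
Iterating this $\lceil3/(c_0r)\rceil$ times gives
$\rho^0_n(t+4r/c_0)\leq\rho^0_n(t)/8+1/(c_0r^2)$. By induction on $i$, starting
from $\rho^0_n\leq1/\de_n$, it follows that $\rho^0_n(8r/c_0)\leq2/(c_0r^2)$.
Using monotonicity, and the bound $1/\de_n$ for $t<8\de_n/c_0$, we get
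$\rho^0_n(t)\leq Ct^{-2}$ for $t\leq1$.

Now apply Proposition~\ref{P:rel}~(a) on $[t,2t]$ to the set
$\xi^n_{0,t}(\La_n)$. By translation invariance, for $t\leq1$,
\[
\rho_n(2t)\leq\rho^0_n(t)+\int_t^{2t}\rho_n(r)k_n(2t-r)\,\di r
\leq Ct^{-2}+C\sqrt t\,\rho_n(t).
\]
So the finite number $M:=\sup_{t\leq t_0}t^2\rho_n(t)$ satisfies
$M\leq4C+4C\sqrt{t_0}\,M$. For small $t_0$, independent of $n$, this gives
$M\leq8C$. Monotonicity takes care of $t_0\leq t\leq1$.\qed

\subsection{Paths started from every site}

\begin{lemma}\label{L:fin}{\bf[Finitely many starting points suffice]}\\
For all $t,L,\eps>0$ there are $L',\eta>0$ with the following property. For
every $n$, and every $A\subset\La_n$ that comes within distance $\eta$ of each
point of $[-L',L']$,
\[
\P\big[\xi^n_{0,t}(A)\cap[-L,L]\neq\xi^n_{0,t}(\La_n)\cap[-L,L]\big]\leq\eps.
\]
\end{lemma}
{\bf Proof} We use twice that, for all sets $B$ and $B'$,
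\begin{equation}\label{add}
\xi^n_{r,t}(B)\setminus\xi^n_{r,t}(B')\subset\xi^n_{r,t}(B\setminus B').
\end{equation}
First, let $h>0$. The set $\xi^n_{0,r}(\La_n)\setminus\xi^n_{-h,r}(\La_n)$ has
density $\rho_n(r)-\rho_n(r+h)$. By (\ref{add}) and Lemma~\ref{L:mom}~(a), this
density at time $t$ is at most $C_t$ times its value at any time $r\leq t$.
Averaging over $r\in[t/2,t]$ and using Lemma~\ref{L:dens}, we find that
\begin{equation}\label{Lip}
\rho_n(t)-\rho_n(t+h)\leq\frac{2C_t}t\,h\,\rho_n(t/2)\leq C'_th.
\end{equation}
Second, by (\ref{add}) and Lemma~\ref{L:mom}~(a), for $r\leq t$,
\[
\E\big[|\xi^n_{0,t}(0)\setminus\xi^n_{0,t}(z)|\big]
\leq C_t\big(\P^z_n[\tau>r]+\sqrt r\big).
\]
Let $d(\eta)$ be the supremum of the left side over $n$ and $|z|\leq\eta$. By
(\ref{near}), $d(0+)=0$.

Now consider a point of $\xi^n_{0,t}(\La_n)\cap[-L,L]$ that is not in
$\xi^n_{0,t}(A)$. Either it is not in $\xi^n_{-h,t}(\La_n)$, or it descends from
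some $x\in\xi^n_{-h,0}(\La_n)$. In the second case, either $|x|>L'$, or there is
a point of $A$ within distance $\eta$ of $x$ from which it does not descend. The
set $\xi^n_{-h,0}(\La_n)$ is independent of the arrows after time zero. By
(\ref{Lip}) and Lemma~\ref{L:mom}~(b), the expected number of points of these
three kinds is at most
\[
(2L+1)C'_th+(2L+1)\rho_n(h)\,C_t\,\omega\Big(\frac2{L'-L}\Big)
+(2L'+1)\rho_n(h)\,d(\eta).
\]
By Lemma~\ref{L:dens}, we can make this less than $\eps$ for all $n$ by
choosing first $h$, then $L'$, and then $\eta$.\qed

\noi{\bf Proof of Theorem~\ref{T:conv}~(b)} For finite $A\subset\R$, let $A_n$
be the set obtained by rounding its points down to $\La_n$. Almost surely, all
paths from $A\times\{S\}$ are continuous at $s$ and avoid $\pm L$ at that time,
by Lemma~\ref{L:tight} and Proposition~\ref{P:semi}. So $\Ni^{S,s,L}(A)$ is
compact. By part~(a), it is the limit in law of $\Ni^{S,s,L}_n(A_n)$, jointly
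for finitely many choices of $A,S,s,L$.

Fix $\eps>0$ and take $L',\eta$ from Lemma~\ref{L:fin} with $t=s-S$. Choose a
finite $A\subset\Di$ that comes within $\eta/2$ of each point of $[-L',L']$ and
avoids the points $x_i$ from part~(a). In the discrete net, the set (\ref{old})
is the union of the sets $\Ni_n(y,s)$ over the occupied sites $y\in[-L,L]$ at
time $s$. Hence, for large $n$,
\begin{equation}\label{ap1}
\P\big[\Ni^{S,s,L}_n(A_n)\neq\Ni^{S,s,L}_n(\La_n)\big]\leq\eps.
\end{equation}
By monotonicity, the same holds with $\La_n$ replaced by $A'_n$, for any finite
$A'\supset A$. Inequality of two compact sets is an open condition, so this
bound passes to the limit. Letting $A'$ increase, we get
\begin{equation}\label{ap2}
\P\big[\Ni^{S,s,L}(A)\neq\Ni^{S,s,L}(\Di')\big]\leq\eps
\end{equation}
for every countable $\Di'\supset\Di$. Since $\eps$ is arbitrary,
$\Ni^{S,s,L}(\Di)$ is a.s.\ compact, has finitely many positions at time $s$,
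and equals $\Ni^{S,s,L}(\Di')$. Comparing two dense sets with their union
shows that the choice of $\Di$ is immaterial. The joint convergence follows
from (\ref{ap1}), (\ref{ap2}) and the convergence for finite sets.\qed

\subsection{Properties of the net}

{\bf Proof of Theorem~\ref{T:prop}} We use an approximating sequence with
$\beta_n=b\de_np_n$.

(a): Put $K_n(t):=\int_0^tk_n$. By (\ref{LF}) and (\ref{LFlim}) with
$\ka_1=\ka_2=0$, the Laplace transforms of $\di K_n$ converge to
$b/(2\la u_\la)$. So $K_n\to K$, where $K$ is concave and $K(t)\leq C\sqrt t$ for
$t\leq1$. For $F(A):=1_{\{|A|\geq2\}}$, we have $S^n_tF(\{x\})=0$ and
$R^n_tF(\{x\})=k_n(t)$. Applying (\ref{Duh}) twice gives
$P^n_tF(\{0\})=K_n(t)+O(K_n(t)^2)$, and we let $n\to\infty$. If $K(t)/t$ were
bounded, then $\la\int e^{-\la t}\di K(t)=b/(2u_\la)$ would be bounded, whereas
$u_\la\to0$ as $\la\to\infty$. By concavity, $K(t)/t\to\infty$. For
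$\psi(\tet)=|\tet|^\alpha$, one has
$u_\la=2^{-1/\alpha}\la^{1/\alpha-1}/(\alpha\sin(\pi/\alpha))$, which gives the
stated formula.

(b): We recall the well-known argument for the discrete system. Put
$\eps:=b\de_n$, and consider (\ref{zeta}) for a finite set $O\subset\La_n$. For
finite $\zeta$, the sums $\sum_{x\notin\zeta,\,y\in\zeta}p_n(y-x)$ and
$\sum_{x\in\zeta,\,y\notin\zeta}p_n(y-x)$ are equal. So $|\zeta^n_t|$ steps up at
$1+\eps$ times the rate at which it steps down, and $(1+\eps)^{-|\zeta^n_t|}$ is
a martingale. Let $\Theta_n$ contain each site independently with probability
$\eps/(1+\eps)$. Then
\[
\P[\xi^n_{-t,0}(\Theta_n)\cap O=\emptyset]=\E\big[(1+\eps)^{-|\zeta^n_t|}\big]
=(1+\eps)^{-|O|},
\]
so the law of $\Theta_n$ is invariant. It converges to the law of $\Theta$. By
Proposition~\ref{P:semi}, $\xi^n_{0,t}(\Theta_n\cap[-L',L'])$ converges in law
to $\xi_{0,t}(\Theta\cap[-L',L'])$. By Lemma~\ref{L:mom}~(b), the other points
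of $\Theta_n$ have on average at most $C_t(2L+1)\,\omega(2/(L'-L))$ descendants
in $[-L,L]$. Letting $n\to\infty$ and then $L'\to\infty$, we see that
$\xi_{0,t}(\Theta)$ and $\Theta$ have the same Laplace functional.

(c): The image of $\Ni_n$ is a discrete net with spacing $\de'_n=c\de_n$ and
exponent $c^{-\alpha}\psi_n(c\tet)$. This exponent tends to $\psi(\tet)$, and
(A2) holds by (\ref{g}). The new kernels satisfy $\beta'_n=(b/c)\de'_np'_n$. Now
apply Theorem~\ref{T:conv}~(a) to both sequences.\qed

\noi{\bf Proof of Corollary~\ref{C:vot}} By (\ref{zeta}), the mixed moments of
$Y^n$ are the Riemann sums for the stated integral, with $\xi^n$ in place of
$\xi$. For distinct $x_1,\ldots,x_m$, the probabilities in these sums converge.
This follows from the convergence of the graphs $\Gamma_n$, since by
Proposition~\ref{P:semi} the sets $\xi_{-t_i,0}(x_i)$ a.s.\ avoid $\partial O$.
By bounded convergence, the moments converge. The variables
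$\int f\,\di Y^n_t$ are bounded uniformly in $n$, so this implies convergence in
law.\qed

\appendix
\section{Approximating walks}

\begin{lemma}\label{L:exist}{\bf[Existence of approximations]}\\
If $\psi$ satisfies (\ref{H}), then there are kernels $p_n$ on $n^{-1}\Z$ that
satisfy {\rm(A1)} and {\rm(A2)}.
\end{lemma}
{\bf Proof} Put $\de:=1/n$ and write
\[
\psi(\tet)=-iv\tet+\tfrac12\sigma^2\tet^2
+\int\big(1-e^{i\tet x}+i\tet x1_{\{|x|\leq1\}}\big)\nu(\di x).
\]
Let $\langle x\rangle$ be a random rounding of $x$ to one of the two nearest
sites, with mean $x$. Put $\sigma_n^2:=\sigma^2+\int(x^2\wedge\de^2)\nu(\di x)$
and $v_n:=v-\int_{\de<|x|\leq1}x\,\nu(\di x)$. Let $p_n$ be the sum of
\begin{itemize}
\item[(i)] the measure $\int_{|x|>\de}\P[\langle x\rangle\in\cdot\,]\,\nu(\di x)$;
\item[(ii)] mass $\sigma_n^2/(2\de^2)$ at each of $\pm\de$;
\item[(iii)] mass $|v_n|/\de$ at $\de\operatorname{sgn}(v_n)$.
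\end{itemize}
We have $|\E[e^{i\tet\langle x\rangle}]-e^{i\tet x}|\leq\tet^2\de^2/2$, and the
exponent of (iii) is $-iv_n\tet+O(\de|v_n|\tet^2)$. By dominated convergence,
$\de^2\nu(|x|>\de)\to0$, $\de v_n\to0$ and $\sigma_n^2\to\sigma^2$. This gives
(A1).

On $\T_n$, part (ii) contributes at least $2\sigma_n^2\tet^2/\pi^2$ to
$\re\psi_n$. Also
$1-\cos\tet x\leq2(1-\cos\tet\langle x\rangle)+\tet^2\de^2$. Hence, on $\T_n$,
\[
\re\psi(\tet)\leq\sigma_n^2\tet^2
+2\int_{|x|>\de}\E[1-\cos\tet\langle x\rangle]\,\nu(\di x)
\leq5\re\psi_n(\tet).
\]
Now (A2) follows from (\ref{H}) by dominated convergence.\qed

\begin{thebibliography}{FINR04}\small

\bibitem[A79]{A79} R.~Arratia. {\em Coalescing Brownian motions on the line.}
Ph.D.\ thesis, University of Wisconsin, Madison, 1979.

\bibitem[Bi99]{Bi99} P.~Billingsley. {\em Convergence of Probability Measures},
2nd ed. Wiley, 1999.

\bibitem[Bo07]{Bo07} V.I.~Bogachev. {\em Measure Theory}, Vol.~II. Springer,
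2007.

\bibitem[BG80]{BG80} M.~Bramson and D.~Griffeath. Asymptotics for interacting
particle systems on $\Z^d$. {\em Z.\ Wahrsch.\ Verw.\ Gebiete} 53, 183--196,
1980.

\bibitem[EFS17]{EFS17} A.~Etheridge, N.~Freeman and D.~Straulino. The Brownian
net and selection in the spatial $\Lambda$-Fleming-Viot process. {\em
Electron.\ J.\ Probab.} 22, 2017.

\bibitem[E97]{E97} S.N.~Evans. Coalescing Markov labelled partitions and a
continuous sites genetics model with infinitely many types. {\em Ann.\ Inst.\
H.\ Poincar\'e Probab.\ Statist.} 33, 339--358, 1997.

\bibitem[EMS13]{EMS13} S.N.~Evans, B.~Morris and A.~Sen. Coalescing systems of
non-Brownian particles. {\em Probab.\ Theory Related Fields} 156, 307--342,
2013.

\bibitem[FINR04]{FINR04} L.R.G.~Fontes, M.~Isopi, C.M.~Newman and
K.~Ravishankar. The Brownian web: characterization and convergence. {\em Ann.\
Probab.} 32, 2857--2883, 2004.

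\bibitem[GH26]{GH26} A.~Greven and F.~den Hollander. Continuum space
hierarchical Cannings process: II. Genealogies and ancestral web.
arXiv:2611.17017.

\bibitem[JS03]{JS03} J.~Jacod and A.N.~Shiryaev. {\em Limit Theorems for
Stochastic Processes}, 2nd ed. Springer, 2003.

\bibitem[MR21]{MR21} T.~Mountford and K.~Ravishankar. Construction and
convergence results for stable webs. arXiv:2106.02944.

\bibitem[MRV19]{MRV19} T.~Mountford, K.~Ravishankar and G.~Valle. A
construction of the stable web. {\em ALEA} 16, 2019. arXiv:1803.06739.

\bibitem[NRS10]{NRS10} C.M.~Newman, K.~Ravishankar and E.~Schertzer. Marking
$(1,2)$ points of the Brownian web and applications. {\em Ann.\ Inst.\ H.\
Poincar\'e Probab.\ Statist.} 46, 537--574, 2010.

\bibitem[Sa99]{Sa99} K.~Sato. {\em L\'evy Processes and Infinitely Divisible
Distributions.} Cambridge University Press, 1999.

\bibitem[SSS09]{SSS09} E.~Schertzer, R.~Sun and J.M.~Swart. Special points of
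the Brownian net. {\em Electron.\ J.\ Probab.} 14, 805--864, 2009.

\bibitem[SSS14]{SSS14} E.~Schertzer, R.~Sun and J.M.~Swart. Stochastic flows in
the Brownian web and net. {\em Mem.\ Amer.\ Math.\ Soc.} 227, 2014.

\bibitem[SSS17]{SSS17} E.~Schertzer, R.~Sun and J.M.~Swart. The Brownian web,
the Brownian net, and their universality. In {\em Advances in Disordered
Systems, Random Processes and Some Applications}, 270--368. Cambridge
University Press, 2017.

\bibitem[SS08]{SS08} R.~Sun and J.M.~Swart. The Brownian net. {\em Ann.\
Probab.} 36, 1153--1208, 2008.

\bibitem[SSY24]{SSY24} R.~Sun, J.M.~Swart and J.~Yu. Universality of the
Brownian net. arXiv:2401.09370.

\bibitem[TW98]{TW98} B.~T\'oth and W.~Werner. The true self-repelling motion.
{\em Probab.\ Theory Related Fields} 111, 375--452, 1998.

\end{thebibliography}
\end{document}
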